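\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem*{question}{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}

\title{The dimension of the real multiplication locus in the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
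We show that, in every genus $g$, the locus of curves whose Jacobians have real multiplication by a field of degree $g$ has dimension at most three. The bound is attained for infinitely many $g$. For real multiplication of degree $d<g$, we show that a family with the largest possible Hodge group has dimension less than $3g/d$.
\end{abstract}

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq 2$. Its Jacobian has \emph{multiplication} by a number field $F$ if there is a unital embedding of $F$ in $\mathrm{End}(\mathrm{Jac}\,X)\otimes\bQ$. It has \emph{real multiplication} if, in addition, $F$ is totally real and acts by self-adjoint operators. In that case the degree $d$ of $F$ divides $g$. When $d=g$, the abelian varieties with real multiplication are parameterized by $g$-dimensional Hilbert modular varieties, whose preimage in the moduli space $\cM_g$ of curves is the \emph{real multiplication locus}. By work of M\"oller \cite{Moller}, this locus contains every algebraically primitive Teichm\"uller curve. Its Deligne-Mumford boundary was studied by Bainbridge-M\"oller \cite{BM1}.

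For $g\leq 3$ the real multiplication locus has dimension $g$. For $g\geq 7$ its expected dimension is negative. Nevertheless, for every prime $p>5$ there are families of genus $\frac{p-1}{2}$ curves with real multiplication by $\bQ(\cos\frac{2\pi}{p})$. Mestre \cite{Mestre} found hyperelliptic ones of dimension two, and Ellenberg \cite{Ellenberg} found ones of dimension three. In the other direction, de Jong-Zhang \cite{dJZ} for $g>4$ and Bainbridge-M\"oller \cite{BM2} for $g=4$ proved that no Hilbert modular variety lies generically in the Torelli locus. This bounds the dimension by $g-1$, which is the best general bound that we know of. We prove that the families of Mestre and Ellenberg are as large as possible.

\begin{theorem}\label{T:main}
Let $Z\subseteq\cM_g$ be an irreducible subvariety. If the Jacobian of a very general curve in $Z$ has multiplication by a number field of degree $g$, then $\dim Z\leq 3$. If the curves in $Z$ are also hyperelliptic, then $\dim Z\leq 2$.
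\end{theorem}

The field need not be totally real and the Jacobians need not be simple. It cannot, however, be replaced by a product of fields. The $(\bZ/2)^3$-covers of $\bP^1$ branched over seven points with distinct local monodromies form a four-dimensional family in genus seven, and their Jacobians are isogenous to products of elliptic curves.

The method also applies to fields of smaller degree.

\begin{theorem}\label{T:main2}
Let $Z\subseteq\cM_g$ be an irreducible subvariety whose very general Jacobian has real multiplication by a field $F$ of degree $d<g$. Set $r=g/d$. If the Hodge group of this Jacobian is the whole group $\mathrm{Res}_{F/\bQ}\mathrm{Sp}_{2r}$ of $F$-linear symplectic automorphisms, then $\dim Z\leq 3r-1$.
\end{theorem}

By Ribet \cite{Ribet}, the hypothesis on the Hodge group holds whenever $r$ is odd and the endomorphism algebra is exactly $F$. For comparison, Ciliberto-van der Geer-Teixidor i Bigas \cite{CGT} bounded the dimension of any family of Jacobians with nontrivial endomorphisms by $2g-2$. Theorem \ref{T:main} also has the following consequence for translation surfaces.

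\begin{corollary}\label{C:rel}
In any genus, an algebraically primitive rank one $\mathrm{GL}(2,\mathbb R)$-invariant subvariety without marked points has rel at most two.
\end{corollary}

\noindent\textbf{Outline of the proof and further questions.} Two of our lemmas use a fact that also appears in Apisa-Aulicino \cite[Proposition 2.2]{AA}: a nonzero rational object that is compatible with the action of $F$ is visible in every eigenspace of $F$. Building on \cite{BM1}, they apply this to a vanishing cycle, and conclude that when an algebraically primitive invariant subvariety loses rank at the boundary, so do all Galois conjugates of its tangent space. We apply it in the interior of moduli space, to the monodromy group of a subvariety (Lemma \ref{L:monodromy}) and to the cohomology of a fixed quotient curve (Lemma \ref{L:rigid}).

If $Z$ is too large, then its curves can be deformed while keeping the periods of three eigenforms constant. Two of these forms determine an \emph{adjoint form}, whose component in the eigenspace of the third is measured by an algebraic function. This function turns out to be constant along the deformation. By Lemma \ref{L:monodromy} and the Ax-Schanuel theorem, such a function must vanish. The vanishing of the adjoint form makes the curves cover a fixed curve, and Lemma \ref{L:rigid} rules this out.

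Section \ref{S:general} contains the general results on monodromy and adjoint forms. Section \ref{S:proof} deduces the theorems from the vanishing statement, Proposition \ref{P:tool}, which is proved in Sections \ref{S:AS} and \ref{S:tool}.

Ellenberg's three-dimensional families are quotients of dihedral covers of $\bP^1$ with six branch points. With $2r+4$ branch points the same construction has $2r+1$ parameters.

\begin{question}
For large $g$, does every three-dimensional component of the real multiplication locus come from dihedral covers? For $d>1$, can $3r-1$ be replaced by $2r+1$ in Theorem \ref{T:main2}?
\end{question}

\subsubsection*{Relation to earlier work.}
The arguments of Hain \cite{Hain} and de Jong-Zhang \cite{dJZ} use the fundamental group of a Shimura variety, so they do not apply to an arbitrary subvariety of one. Adjoint forms were introduced by Collino-Pirola \cite{CP} to compute the infinitesimal invariant of the Ceresa cycle, and the function used below is a component of that invariant. The construction of the quotient curve in Lemma \ref{L:rigid} is the Castelnuovo-de Franchis argument in families; see Pirola-Zucconi \cite{PZ} and Gonz\'alez-Alonso-Stoppino-Torelli \cite{GST}. Lemma \ref{L:Castelnuovo} is a form of Green's strong Castelnuovo lemma \cite{Green}. We include proofs of both. The Ax-Schanuel theorem that we use is due to Bl\'azquez-Sanz-Casale-Freitag-Nagloo \cite{BCFN}. For other applications of Ax-Schanuel theorems to Hodge loci, see Baldi-Klingler-Ullmo \cite{BKU}.

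\section{Monodromy and adjoint forms}\label{S:general}

In the sequel, $Z$ has positive dimension and is as in Theorem \ref{T:main} (\emph{Case A}) or Theorem \ref{T:main2} (\emph{Case B}). We freely replace $Z$ by a finite cover or a dense Zariski open subset. So we may assume the following.
\begin{itemize}
\item $Z$ is smooth, is quasi-finite over $\cM_g$, and carries a family of curves $\pi:\cX\to Z$ with a section $o$.
\item $F$ acts on the variation of Hodge structure $H_\bQ=R^1\pi_*\bQ$.
\item The Zariski closure $G$ of the monodromy group is connected.
\end{itemize}
Let $H=H_\bQ\otimes\bC$, with cup product $\langle\cdot,\cdot\rangle$ and Gauss-Manin connection $\nabla$, and let $\fg$ be the complex Lie algebra of $G$. We have $H=\bigoplus_\sigma V_\sigma$, where $V_\sigma$ is the eigenspace for the embedding $\sigma:F\to\bC$. Each $V_\sigma$ is flat and is compatible with the Hodge decomposition. It has rank two in Case A. In Case B the $V_\sigma$ are pairwise orthogonal symplectic subspaces of rank $2r$.

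We use two standard facts about a polarized variation of Hodge structure over a smooth variety; see Deligne \cite{DeligneHodge} and Andr\'e \cite[Theorem 1]{Andre}. The identity component of the Zariski closure of the monodromy is a semisimple normal subgroup of the Mumford-Tate group of a Hodge generic point. If this identity component is trivial, then the variation is locally constant. In particular, $G$ is nontrivial by the Torelli theorem.

\begin{lemma}\label{L:monodromy}
In Case A, $\fg$ surjects onto each $\fsl(V_\sigma)$. In Case B, $\fg=\bigoplus_\sigma\fsp(V_\sigma)$. In both cases, if $Y\subseteq Z$ is an irreducible subvariety of positive dimension that contains a Hodge generic point of $Z$, then the monodromy over the smooth locus of $Y$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
A nontrivial connected $\bQ$-subgroup of $G$ acts nontrivially on some $V_\sigma$. Since $\mathrm{Aut}(\bC)$ preserves the subgroup and permutes the $V_\sigma$ transitively, it acts nontrivially on every $V_\sigma$.

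Apply this to $G$ itself. In Case A the image of $\fg$ in $\mathfrak{gl}(V_\sigma)$ is nonzero and semisimple, so it is $\fsl(V_\sigma)$. In Case B, $\fg$ is an ideal of $\bigoplus_\sigma \fsp(V_\sigma)$ with nonzero projection to each summand, so it is everything.

Now let $G_Y\subseteq G$ be the connected algebraic monodromy group of $Y$. It is nontrivial by the Torelli theorem. A very general point of $Y$ is Hodge generic in $Z$, so $G_Y$ is normal in $G$. The image of $\fg$ in each $\mathfrak{gl}(V_\sigma)$ is simple, and so, by the first paragraph, the Lie algebra of $G_Y$ surjects onto it. The complementary ideal of $\fg$ therefore acts trivially on every $V_\sigma$ and is zero.
\end{proof}

Write $\fg=\bigoplus_i\fg_i$ as a sum of simple ideals. Let $U_i$ be the sum of the $V_\sigma$ on which $\fg_i$ acts nontrivially. By Lemma \ref{L:monodromy}, $H=\bigoplus_i U_i$. This sum is orthogonal, since $U_i=\fg_iU_i$ and $\fg_i$ annihilates the other summands. The $U_i$ are permuted transitively by $\mathrm{Aut}(\bC)$, so they have a common rank $2k$. Since $H^{1,0}$ and $H^{0,1}$ are isotropic, $U_i^{1,0}$ has rank $k$.

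At a point of $Z$, let $h$ be the operator that is $1$ on $H^{1,0}$ and $-1$ on $H^{0,1}$. It lies in the Lie algebra of the generic Mumford-Tate group, so it normalizes $\fg$. Hence $h=h_0+\sum_i h_i$, where $h_i\in\fg_i$ and $h_0$ commutes with $\fg$ and $F$. By Schur's lemma, $h_0$ is a scalar on each $V_\sigma$. In Case B, $h_0=0$ since $h$ has trace zero on each $V_\sigma$. In Case A there are two kinds of index.
\begin{itemize}
\item If $h_i=0$, call $i$ \emph{fixed}. Then $h$ is a scalar on each $V_\sigma\subseteq U_i$, and so $U_i^{1,0}$ is flat.
\item If $h_i\neq0$, call $i$ \emph{moving}. Then $h$ has eigenvalues $1$ and $-1$ on each $V_\sigma\subseteq U_i$, so $h=h_i$ on $U_i$. These $V_\sigma$ are isomorphic representations of $G$, and the isomorphisms match the lines $V_\sigma^{1,0}$. So $U_i^{1,0}$ is locally determined by one holomorphic map $\tau_i$ from $Z$ to $\bP^1$.
\end{itemize}
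By the Torelli theorem there are at least $\dim Z$ moving indices. If $I$ is a set of moving indices, let $\cK_I$ be the sum of the $U_i^{1,0}$ for which $i$ is fixed or belongs to $I$. Let $T_I\subseteq TZ$ be the common kernel of the $d\tau_i$ with $i\in I$.

For $\xi\in T_zZ$ and $\omega\in H^{1,0}_z$, let $\xi\cdot\omega\in H_z/H_z^{1,0}$ be the class of the derivative along $\xi$ of any extension of $\omega$ to a section of $H^{1,0}$. This is the cup product of $\omega$ with the Kodaira-Spencer class of $\xi$. We say that $\xi$ \emph{kills} $\omega$ if $\xi\cdot\omega=0$. In Case A, the vectors in $T_I$ kill all of $\cK_I$. In Case B, killing a form in $V_\sigma^{1,0}$ imposes at most $r$ linear conditions on $\xi$. Killing two of them imposes at most $2r-1$, because $\langle\xi\cdot\omega,\omega'\rangle=\langle\xi\cdot\omega',\omega\rangle$.

We now recall adjoint forms. Let $X$ be the fiber over $z$. A vector $\xi\in T_zZ$ determines the Kodaira-Spencer extension
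\[ 0\to T_X\to E_\xi\to\cO_X\to0, \]
where $E_\xi$ consists of the pairs $(v,\lambda)\in T\cX|_X\times\bC$ with $d\pi(v)=\lambda\xi$. A form $\omega$ extends to a section $\tilde\omega$ of $E_\xi^*$ if and only if $\xi$ kills it. The extension is unique if we require it to vanish on $(do(\xi),1)$. If $\xi$ kills $\omega$ and $\omega'$, their \emph{adjoint form} is
\[ \theta_\xi(\omega,\omega')=\tilde\omega(\tilde\xi)\,\omega'-\tilde\omega'(\tilde\xi)\,\omega\in H^{1,0}_z, \]
where $\tilde\xi$ is any local lift of $1$ to $E_\xi$. It does not depend on the lift. It is linear in $\xi$, is bilinear and alternating in the forms, and depends algebraically on the data. If $\xi$ kills three forms, then the definition gives
\begin{equation}\label{E:three}
\theta_\xi(\omega_1,\omega_2)\,\omega_3+\theta_\xi(\omega_2,\omega_3)\,\omega_1+\theta_\xi(\omega_3,\omega_1)\,\omega_2=0 .
\end{equation}
We call $\theta_\xi(\omega,\omega')$ \emph{trivial} if it lies in the span of $\omega$ and $\omega'$. Using other extensions of $\omega$ and $\omega'$ changes it by an element of this span.

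\begin{lemma}\label{L:hyp}
If the curves in $Z$ are hyperelliptic, then all adjoint forms are trivial.
\end{lemma}

\begin{proof}
The hyperelliptic involution $\iota$ acts on $E_\xi$, and $-\iota^*\tilde\omega$ is another extension of $\omega$. So $\theta=\theta_\xi(\omega,\omega')$ agrees with $\iota^*\theta=-\theta$ modulo the span of $\omega$ and $\omega'$.
\end{proof}

Suppose that $S$ is a polydisk with a holomorphic map to $Z$, and that $\omega_1$ and $\omega_2$ are sections of $H^{1,0}$ over $S$ that are flat, i.e., have constant periods. Then the multivalued functions $z_j=\int_o\omega_j$ define closed holomorphic $1$-forms $dz_j$ on the total space $\cX_S$. These restrict to the extensions $\tilde\omega_j$ above. Setting $\Theta=dz_1\wedge dz_2$, the form $\theta_\xi(\omega_1,\omega_2)$ is the restriction to the fiber of the contraction of $\Theta$ with a lift of $\xi$.

\begin{lemma}\label{L:closed}
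In this situation, the $H$-valued $1$-form $\xi\mapsto\theta_\xi(\omega_1,\omega_2)$ on $S$ is closed.
\end{lemma}

\begin{proof}
Trivialize $\cX_S$ smoothly as $X\times S$ and let $\gamma$ be a loop in $X$. Up to sign, the $1$-form $\xi\mapsto\int_\gamma\theta_\xi(\omega_1,\omega_2)$ is the integral of the closed form $\Theta$ along the fibers of $\gamma\times S\to S$.
\end{proof}

\begin{lemma}\label{L:rigid}
Let $\Delta\to Z$ be a nonconstant holomorphic map from a disk whose image contains a Hodge generic point. Let $\omega_1$ and $\omega_2$ be linearly independent flat sections of $H^{1,0}$ over $\Delta$. Then their adjoint form is nontrivial at some point of $\Delta$.
\end{lemma}

\begin{proof}
Suppose not. If $t$ is the coordinate on $\Delta$, then $\Theta=dt\wedge(\lambda_1dz_1+\lambda_2dz_2)$ for holomorphic functions $\lambda_j(t)$. The closed forms
\[ \eta_1=dz_1-\lambda_2\,dt,\qquad \eta_2=dz_2+\lambda_1\,dt \]
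then satisfy $\eta_1\wedge\eta_2=0$. So $\eta_2=x\eta_1$ for a meromorphic function $x$ on $\cX_\Delta$ that is nonconstant on each fiber. Differentiating shows that $dx=y\eta_1$ for a meromorphic function $y$, and then that $dy\wedge\eta_1=0$.

Near a general point of the central fiber there are coordinates $(\zeta,t)$ with $\eta_1=d\zeta$, and in these coordinates $x$ and $y$ depend only on $\zeta$. So the irreducible polynomial relation between $x$ and $y$ on the central fiber holds on all of $\cX_\Delta$. Let $C$ be the smooth projective model of the plane curve that it defines. Each fiber covers $C$, and $\omega_1$ is the pullback of $dx/y$. Hence $C$ has positive genus, and the meromorphic map $\cX_\Delta\to C$ is holomorphic.

The image of $H^1(C;\bQ)$ is a nonzero flat subspace of $H_\bQ$ whose Hodge decomposition is constant over $\Delta$. The same is true of its $F$-span $A$. Being a nonzero vector space over $F$, the space $A$ has a nonzero component in every $V_\sigma$. Being a sub-Hodge structure at a Hodge generic point, it is $G$-invariant. Each $V_\sigma$ is irreducible by Lemma \ref{L:monodromy}, so $A=H_\bQ$. The Hodge structure is therefore constant over $\Delta$, which contradicts the Torelli theorem.
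\end{proof}

\begin{lemma}\label{L:Castelnuovo}
Suppose that $\xi$ kills a subspace $\cK\subseteq H_z^{1,0}$ of dimension $m\geq2$, that $\theta_\xi(\cK,\cK)\subseteq\cK$, and that some pair of independent forms in $\cK$ has nontrivial adjoint form. Then $m\geq3$ and the image $Y$ of $X$ in $\bP(\cK^*)$ is a rational normal curve.
\end{lemma}

\begin{proof}
It is clear that $m\geq3$. Suppose that $Y$ is not a rational normal curve, so that it has degree at least $m$. Let $\omega_1\in\cK$ be general. By the general position theorem \cite[Chapter III, \S1]{ACGH}, the hyperplane $\mathrm{Ann}(\omega_1)\subset\cK^*$ contains $m$ points of $Y$, any $m-1$ of which are linearly independent.

Let $T=\theta_\xi(\omega_1,\cdot)\in\mathrm{End}(\cK)$. Equation \eqref{E:three} gives a quadric that contains $Y$. Evaluating it at one of our points $y$ gives
\[ (T\omega_2)(y)\,\omega_3(y)=(T\omega_3)(y)\,\omega_2(y)\qquad\text{for all }\omega_2,\omega_3\in\cK . \]
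So all $m$ points are eigenvectors of $T^*$, which must then be a scalar on $\mathrm{Ann}(\omega_1)$. This says that $T\omega$ lies in the span of $\omega$ and $\omega_1$ for all $\omega\in\cK$. By continuity every independent pair has trivial adjoint form, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:main2} assuming Proposition \ref{P:tool}}\label{S:proof}

Given forms $\omega_1$ and $\omega_2$, we write $N$ for their span and $N^\perp\subseteq H$ for its orthogonal complement.

\begin{proposition}\label{P:tool}
Suppose that one of the following holds.
\begin{itemize}
\item[(A)] We are in Case A and $\dim Z\geq4$. The bundle $\cK$ is $\cK_I$ for a set $I$ of two moving indices, and $V_c\subseteq U_j$ for a moving index $j\notin I$.
\item[(B)] We are in Case B and $\dim Z\geq3r$. The bundle $\cK$ is $V_a^{1,0}$, and $a$ and $c$ are any embeddings of $F$.
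\end{itemize}
Then, for $(z,\omega_1,\omega_2)$ in a dense Zariski open subset of $\cK\oplus\cK$ and every $\xi\in T_zZ$ that kills $\omega_1$ and $\omega_2$, the form $\theta_\xi(\omega_1,\omega_2)$ is orthogonal to $V_c\cap N^\perp$.
\end{proposition}

In both settings $\cK$ is the intersection of $H^{1,0}$ with a flat subbundle. So a vector $\xi$ that kills $\omega_1$ and $\omega_2$ lifts uniquely to a tangent vector $w$ of $\cK\oplus\cK$ with $\nabla_w\omega_1=\nabla_w\omega_2=0$.

\begin{proof}[Proof of Theorem \ref{T:main2} given Proposition \ref{P:tool}:]
Suppose that $\dim Z\geq 3r$, and fix $a$. Apply Proposition \ref{P:tool} for every $c$. On a dense open subset of $V_a^{1,0}\oplus V_a^{1,0}$, every adjoint form $\theta_\xi(\omega_1,\omega_2)$ is orthogonal to $N^\perp$, and so is trivial.

Shrink this open set so that $\nabla(\omega_1,\omega_2)$ has constant rank. Its kernel is nonzero since $\dim Z>2r-1$. So the periods of $\omega_1$ and $\omega_2$ are constant on a submanifold of positive dimension through each point, and this submanifold is immersed in $Z$. A disk in such a submanifold, through a point lying over a Hodge generic point of $Z$, contradicts Lemma \ref{L:rigid}.
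\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} given Proposition \ref{P:tool}:]
Shrink $Z$ so that each $T_I$ has constant rank.

\begin{sublemma}\label{SL:nontrivial}
Suppose that $2\leq|I|<\dim Z$. After shrinking $Z$, at every point there are $\xi\in T_I$ and independent forms $\omega,\omega'\in\cK_I$ such that $\theta_\xi(\omega,\omega')$ is nontrivial.
\end{sublemma}

\begin{proof}
The set of points where this fails is Zariski closed. Suppose that it is all of $Z$. Since $T_I\neq0$, there is a disk through a Hodge generic point on which $\tau_i$ is constant for all $i\in I$. On this disk $\cK_I$ is flat, and two independent flat sections of it contradict Lemma \ref{L:rigid}.
\end{proof}

If the curves are hyperelliptic and $\dim Z\geq3$, then Sublemma \ref{SL:nontrivial} with $|I|=2$ contradicts Lemma \ref{L:hyp}. This proves the second claim of the theorem. For the first claim, suppose that $\dim Z\geq4$. It suffices to show that the curves are hyperelliptic.

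We first observe that
\begin{equation}\label{E:closedK}
\theta_\xi(\cK_I,\cK_I)\subseteq\cK_I\qquad\text{for }\xi\in T_I\text{ and }|I|\in\{2,3\}.
\end{equation}
If $|I|=2$, then Proposition \ref{P:tool} and continuity show that these adjoint forms are orthogonal to $U_j$ for every moving $j\notin I$. So they have no component in $U_j$. The case $|I|=3$ follows by bilinearity, since any two eigenforms in $\cK_I$ lie in $\cK_{I'}$ for some pair $I'\subset I$, and $T_I\subseteq T_{I'}$.

Let $X$ be a curve in $Z$. By \eqref{E:closedK}, Sublemma \ref{SL:nontrivial} and Lemma \ref{L:Castelnuovo}, the image $Y_I$ of $X$ in $\bP(\cK_I^*)$ is a rational normal curve whenever $|I|\in\{2,3\}$. Moreover, the common rank $m$ of the $\cK_I$ with $|I|=2$ is at least three. Since $m\geq2k$, it follows that $m>k+1$.

Let $L_I\subseteq\bC(X)$ be the function field of $Y_I$, which is generated by the ratios of forms in $\cK_I$. If a pair $I$ is contained in a triple $J$, then $Y_I$ is a linear projection of $Y_J$. Comparing degrees gives
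\[ [L_J:L_I]\,(m-1)\leq m+k-1<2(m-1), \]
and so $L_I=L_J$. Any two pairs are joined by a chain of triples, so all the $L_I$ are equal to one rational function field $L$. The ratio of any two eigenforms lies in some $L_I$, and hence in $L$. So the canonical image of $X$ is rational, and $X$ is hyperelliptic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rel}:]
Let $\cM$ be such an invariant subvariety, so that its field of definition has degree $g$ and $\dim\bP\cM=1+\mathrm{rel}(\cM)$. By Filip \cite{Filip}, if $(X,\omega)\in\cM$, then $\mathrm{Jac}\,X$ has real multiplication by this field with $\omega$ as an eigenform. A given curve has only countably many such eigenforms up to scale. So the image of $\bP\cM$ in $\cM_g$ has dimension $1+\mathrm{rel}(\cM)$, and Theorem \ref{T:main} applies.
\end{proof}

\section{Algebraic sections with nontrivial isoperiodic deformations}\label{S:AS}

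We will use the following case of \cite[Theorem A]{BCFN}.

\begin{theorem}[Bl\'azquez-Sanz-Casale-Freitag-Nagloo]\label{T:AS}
Let $G$ be a connected semisimple group. Let $\widehat P\to P$ be an algebraic principal $G$-bundle over a smooth irreducible variety, with an algebraic flat connection whose monodromy is Zariski dense in $G$. Let $W\subseteq\widehat P$ be an irreducible algebraic subvariety, $\cL$ a horizontal leaf, and $\cW\subseteq W\cap\cL$ an irreducible analytic subvariety. If $\dim W<\dim\cW+\dim G$, then the image of $\cW$ in $P$ lies in an irreducible subvariety over which the monodromy is not Zariski dense in $G$.
\end{theorem}

\begin{lemma}\label{L:AS}
Let $P$ be a smooth irreducible variety with a dominant map to $Z$. Let $s$ be an algebraic section over $P$ of $H^{\oplus n}\oplus\bC$, where $\fg$ acts trivially on $\bC$. Suppose that, at every $x\in P$, the kernel of
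\[ \nabla s:T_xP\to H_x^{\oplus n}\oplus\bC \]
contains a vector with nonzero image in $TZ$. Then the image of $\nabla s$ contains $\fg\cdot s(x)$ for all $x$ in a dense Zariski open subset of $P$.
\end{lemma}

\begin{proof}
Shrink $P$ so that $\mathrm{im}\,\nabla s$ and $\mathrm{im}\,\nabla s+\fg\cdot s$ have constant ranks $\rho$ and $\rho'$. Suppose, for a contradiction, that $\rho<\rho'$.

Let $\widehat P\to P$ be the bundle of $G$-frames of $H$. It is algebraic, as is its connection, by Deligne \cite{DeligneRH}. Under a dominant map of smooth varieties, the image of the fundamental group has finite index. Since $G$ is connected, the monodromy over $P$ is therefore Zariski dense in $G$.

Writing $s$ in a frame gives an algebraic map $\hat s$ from $\widehat P$ to a fixed vector space. Its derivative is given by $\nabla s$ in the horizontal directions and by the action of $\fg$ in the vertical ones. So $\hat s$ has rank $\rho'$, and its restriction to a horizontal leaf has rank $\rho$.

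Choose $\hat x\in\widehat P$ lying over a Hodge generic point of $Z$, and let $\cL$ be the leaf through $\hat x$. Let $W$ and $\cW$ be the components through $\hat x$ of the fibers of $\hat s$ and $\hat s|_\cL$. Then
\[ \dim W=\dim P+\dim G-\rho'<\dim P-\rho+\dim G=\dim\cW+\dim G . \]
By Theorem \ref{T:AS}, the image of $\cW$ lies in a subvariety $P'\subseteq P$ whose monodromy is not Zariski dense in $G$. The tangent space of $\cW$ is $\ker\nabla s$. So, by hypothesis, the closure $Y$ of the image of $P'$ in $Z$ has positive dimension. It also contains a Hodge generic point. By Lemma \ref{L:monodromy} the monodromy over $Y$, and hence over $P'$, is Zariski dense in $G$. This is a contradiction.
\end{proof}

\section{Proof of Proposition \ref{P:tool}}\label{S:tool}

If $c=a$ and $r=2$ in setting (B), then $V_c\cap N^\perp=N$. There is nothing to prove in that case, since $H^{1,0}$ is isotropic, so we exclude it.

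Let $P$ be the variety of tuples $x=(z,\omega_1,\omega_2,\omega_3)$, where $\omega_1,\omega_2\in\cK_z$ and $\omega_3\in V_{c,z}^{1,0}$ are linearly independent. Set $B=V_c\cap N^\perp$. This is a vector bundle over $P$, and $\omega_3$ is a section of it. For $w\in T_xP$ with image $\xi\in T_zZ$ and $\nabla_w\omega_1=\nabla_w\omega_2=0$, we abbreviate $\theta_\xi(\omega_1,\omega_2)$ to $\theta_w$.

At every point of $P$, some nonzero $\xi\in T_zZ$ kills all three forms. Indeed, this requires at most three linear conditions in (A), and at most $3r-1$ in (B). Such a $\xi$ lifts to a vector $w\in T_xP$ with
\begin{equation}\label{E:kernel}
\nabla_w\omega_1=\nabla_w\omega_2=\nabla_w\omega_3=0 .
\end{equation}

\begin{lemma}\label{L:submersion}
After shrinking $P$, for every $x\in P$ and $u\in B_x$ there is $w\in T_xP$ with $\nabla_w(\omega_1,\omega_2,\omega_3)=(0,0,u)$.
\end{lemma}

\begin{proof}
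By \eqref{E:kernel}, Lemma \ref{L:AS} applies to the section $(\omega_1,\omega_2,\omega_3)$. So it suffices to find $A\in\fg$ with $A\omega_1=A\omega_2=0$ and $A\omega_3=u$.

In (A), and in (B) when $c\neq a$, the simple ideal of $\fg$ that acts on $V_c$ annihilates $N$ and moves $\omega_3$ to any vector of $V_c$. If $c=a$, identify $\fsp(V_a)$ with the symmetric bilinear forms on $V_a$ by $A\mapsto q=\langle A\,\cdot,\cdot\rangle$. We need
\[ q(\omega_1,\cdot)=q(\omega_2,\cdot)=0,\qquad q(\omega_3,\cdot)=\langle u,\cdot\rangle . \]
Since $u\in N^\perp$, these prescriptions are symmetric on the span of the three independent vectors $\omega_j$. So they extend to a symmetric form on $V_a$.
\end{proof}

Shrink $P$ further so that $\nabla(\omega_1,\omega_2)$ has constant rank. Then $P$ is foliated by submanifolds on which the periods of $\omega_1$ and $\omega_2$ are constant. Let $S$ be a small polydisk in a leaf. Over $S$, both $N$ and $B$ are constant subspaces of $H$, and $\omega_3:S\to B$ is a submersion by Lemma \ref{L:submersion}. We may assume that its fibers are connected.

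\begin{lemma}\label{L:Hessian}
There is a holomorphic function $\Phi$ on $\omega_3(S)\subseteq B$ such that
\[ \langle\theta_w,u\rangle=d^2\Phi_{\omega_3}(\nabla_w\omega_3,u)\qquad\text{for all }w\in TS\text{ and }u\in B . \]
\end{lemma}

\begin{proof}
By Lemma \ref{L:closed}, there is a holomorphic map $\Psi:S\to H$ with $d\Psi(w)=\theta_w$. Set $\varphi=\langle\Psi,\omega_3\rangle$. Both $\theta_w$ and $\omega_3$ are holomorphic forms, so they are orthogonal, and hence
\[ d\varphi(w)=\langle\Psi,\nabla_w\omega_3\rangle . \]
It follows that $\varphi=\Phi\circ\omega_3$ for some $\Phi$, and that $d\Phi_{\omega_3}(u)=\langle\Psi,u\rangle$ for all $u\in B$. Differentiating the last identity along $w$ gives the claim.
\end{proof}

Let $Q$ be the total space of $B$ over $P$. Define a function $\Gamma$ on $Q$ by
\[ \Gamma(x,u)=\langle\theta_\xi(\omega_1,\omega_2),u\rangle , \]
where $\xi\in T_zZ$ is any vector that kills $\omega_1$ and $\omega_2$ and satisfies $\xi\cdot\omega_3\equiv u$ modulo $H^{1,0}$. Such a $\xi$ exists by Lemma \ref{L:submersion}, and it lifts to a vector $w\in T_xS$ with $\nabla_w\omega_3=u$. By Lemma \ref{L:Hessian},
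\[ \Gamma(x,u)=d^2\Phi_{\omega_3}(u,u)\qquad\text{on }Q|_S=S\times B . \]
So $\Gamma$ does not depend on $\xi$. It is algebraic, since $\xi$ solves a linear system of constant rank with algebraic coefficients. The last formula also shows that, for $w\in TQ$,
\begin{equation}\label{E:firstintegral}
\nabla_w(\omega_1,\omega_2,\omega_3,u)=0\quad\Longrightarrow\quad d\Gamma(w)=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:tool}:]
We will show that $\Gamma=0$. Consider the algebraic section $s=(\omega_1,\omega_2,\omega_3,u,\Gamma)$ over $Q$. A vector as in \eqref{E:kernel} lifts to $S\times B$ with $u$ constant. By \eqref{E:firstintegral} this lift lies in $\ker\nabla s$. So Lemma \ref{L:AS} applies to $s$.

Fix a general point of $Q$. Let $A\in\fg$ be the component of $h$ in the simple ideal that acts on $V_c$. Then $A$ agrees with $h$ on $V_c$. It acts on $N$ by a scalar $\epsilon$, which is $1$ if $c=a$ in (B) and is $0$ otherwise. By Lemma \ref{L:AS}, there is a tangent vector $w$ to $Q$ with
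\[ \nabla_ws=(A\omega_1,A\omega_2,A\omega_3,Au,0). \]

We compare $w$ with the tangent vector $w'$ at $t=0$ to the curve
\[ t\mapsto(z,e^{tA}\omega_1,e^{tA}\omega_2,e^{tA}\omega_3,e^{tA}u). \]
This curve lies in $Q$ for small $t$, since $e^{tA}$ is symplectic and preserves $N$, $V_c$ and $V_c^{1,0}$. Along it, $\omega_1$ and $\omega_2$ are multiplied by $e^{\epsilon t}$, the form $\omega_3$ by $e^{t}$, and the class of $u$ modulo $H^{1,0}$ by $e^{-t}$. The vector $\xi$ in the definition of $\Gamma$ is therefore multiplied by $e^{-2t}$, and $\Gamma$ itself by $e^{(2\epsilon-3)t}$. Hence
\[ \nabla_{w'}s=(A\omega_1,A\omega_2,A\omega_3,Au,(2\epsilon-3)\Gamma). \]
Applying \eqref{E:firstintegral} to $w'-w$ gives $(2\epsilon-3)\Gamma=0$. So $\Gamma$ vanishes at a general point of $Q$, and hence identically.

It follows that the Hessian $d^2\Phi$ vanishes on every $S$. By Lemma \ref{L:Hessian}, $\theta_w$ is orthogonal to $B$ for every $w\in TS$. Every $\xi$ that kills $\omega_1$ and $\omega_2$ is the image of such a $w$. The image of $P$ in $\cK\oplus\cK$ is dense and open, so the proof is complete.
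\end{proof}

\end{document}
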